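\documentclass{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\title{On the Torelli group of hyperk\"ahler fourfolds of $K3^{[2]}$ type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem{nota}{Notation}

\newcommand{\m}{\mathrm{MCG}}
\newcommand{\z}{\mathbb Z}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Teich}{\mathrm{Teich}}

\begin{document}
\maketitle

\begin{abstract}
We show that the smooth Torelli group of a hyperk\"ahler fourfold of $K3^{[2]}$ type is non-trivial, and we determine it away from the prime $2$. It maps onto $\z_3^{23}$, and the kernel is a finite $2$-group which needs at least $6070$ generators. It follows that the Teichm\"uller space has $2^N3^{23}$ connected components for some $N\geq 6070$.
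\end{abstract}

\section{Introduction}
For a closed smooth manifold $M$, write $\m(M)$ for the group of self-diffeomorphisms modulo isotopy. The Torelli group $I(M)$ is the kernel of the action of $\m(M)$ on $H^*(M;\z)$. When $M$ is hyperk\"ahler, this group accounts for the difference between the Teichm\"uller space and the moduli space of marked manifolds. It acts on the Teichm\"uller space and does not change periods.

Verbitsky's global Torelli theorem \cite{Ver,Loo} describes each connected component of the Teichm\"uller space, but does not count the components. The finiteness of $I(M)$ was asserted in \cite{Ver} and later withdrawn. Kreck and Su \cite{KS21} had shown that $I(M)$ is infinite for the generalized Kummer fourfold. They also proved that it is finite for the Hilbert scheme of two points on a $K3$ surface. This leaves the question of what that finite group is. To our knowledge, it was not even known whether it is trivial.

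Throughout the paper $M$ is the smooth $8$-manifold underlying this Hilbert scheme. It also underlies every hyperk\"ahler manifold of $K3^{[2]}$ type, for instance the variety of lines on a smooth cubic fourfold.

\begin{thm}\label{main}
Let $M$ be a hyperk\"ahler manifold of $K3^{[2]}$ type. Then
\begin{enumerate}
\item There is a short exact sequence
$$1\longrightarrow I_2(M)\longrightarrow I(M)\stackrel{S}{\longrightarrow}\Hom(H^2(M),\z_3)\cong\z_3^{23}\longrightarrow 1,$$
in which $I_2(M)$ is a finite $2$-group.
\item For $h\in\m(M)$, $f\in I(M)$ and $x\in H^2(M)$ one has
$$S(h^{-1}fh)(h^*x)=S(f)(x).$$
\item There is a homomorphism
$$\tau\colon I(M)\longrightarrow H_4(M;\z_2)^{22}\cong\z_2^{6072}$$
whose image has index at most $4$.
\item $\tau$ vanishes on diffeomorphisms homotopic to the identity. Hence the elements of $I(M)$ represent at least $2^{6070}$ homotopy classes of maps.
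\end{enumerate}
\end{thm}

\begin{rmk}
The theorem decides the triviality question and computes the odd part of $I(M)$. It does not give the exact order of $I_2(M)$, for which we prove only a lower bound.
\end{rmk}

Let $\Teich(M)$ be the space of complex structures on $M$ which are hyperk\"ahler of $K3^{[2]}$ type, modulo diffeomorphisms isotopic to the identity.

\begin{cor}\label{teich}
The group $I(M)$ acts freely on the set of connected components of $\Teich(M)$. The number of components is $2^N3^{23}$ for some $N\geq 6070$.
\end{cor}

Here is an outline of the proof. We follow the approach of Kreck and Su \cite{KS21,KS19}, in which Kreck's modified surgery \cite{Kre} is applied to mapping tori. Finiteness of $I(M)$ depends only on the rational cohomology ring. The torsion found here comes from two integral properties of $M$, recorded in \S\ref{sec:basic}. First, both $p_1(M)$ and the cubes of degree $2$ classes are divisible by $3$. Second, there is a class $\delta$ with $x^2\equiv\delta x \pmod 2$ for all $x\in H^2(M)$.

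In \S\ref{sec:bord} we show that the mapping torus gives a surjection from $I(M)$ onto a quotient of the $9$-dimensional bordism group of the normal $3$-type, and that the kernel has exponent dividing $8$. In \S\ref{sec:comp} the first property yields a Kreck--Stolz type invariant $S$, which detects all odd torsion of this bordism group. The second yields secondary cohomology classes on the mapping torus. These define $\tau$, in analogy with the Johnson homomorphism for surfaces.

\section{Basic properties of $M$}\label{sec:basic}
In \S\ref{sub:coh} we quote the integral cohomology ring of $M$. In \S\ref{sub:post} we describe the third Postnikov stage. Coefficients are integral unless indicated.

\subsection{Cohomology and characteristic classes}\label{sub:coh}
The cohomology of $M$ is torsion free and vanishes in odd degrees, with $b_2=23$ and $b_4=276$. For the Beauville--Bogomolov form $(\ ,\ )$ there is an orthogonal splitting $H^2(M)=\Lambda\oplus\z\delta$, where $\Lambda$ is the $K3$ lattice and $(\delta,\delta)=-2$.

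\begin{nota}
Fix a basis $a_1,\dots,a_{22}$ of $\Lambda$, and let $(b_{ij})$ be the inverse of its Gram matrix. Put $q=\frac12\sum b_{ij}a_ia_j$. This polynomial is integral, since $\Lambda$ is even and unimodular.
\end{nota}

\begin{prop}[\cite{BNS,OG,Shen}]\label{ring}\
\begin{enumerate}
\item $\langle x^3y,[M]\rangle=3(x,x)(x,y)$ for $x,y\in H^2(M)$.
\item The cup product $\mathrm{Sym}^2H^2(M)\to H^4(M)$ is injective. A basis of $H^4(M)$ is
$$a_ia_j\ (i<j),\qquad a_i\delta,\qquad \tfrac12(a_i^2-a_i\delta),\qquad v=\tfrac1{10}(\delta^2+q).$$
\item $c_2(M)=24v-3\delta^2$.
\end{enumerate}
\end{prop}

Since $c_1(M)=0$, it follows that
\begin{equation}\label{char}
w_2(M)=0,\qquad w_4(M)=\delta^2,\qquad p_1(M)\equiv0\pmod 3.
\end{equation}
The kernel of $\mathrm{Sym}^2H^2(M;\z_2)\to H^4(M;\z_2)$ has the basis
$$r_0=\delta^2+q,\qquad r_j=a_j^2+a_j\delta\quad(1\leq j\leq22).$$
In particular
\begin{equation}\label{square}
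x^2=\delta x\qquad\text{for all }x\in H^2(M;\z_2).
\end{equation}
By (2) and the hard Lefschetz theorem, $H^*(M;\mathbb Q)$ is generated in degree $2$. So a diffeomorphism which acts trivially on $H^2(M)$ lies in $I(M)$. By (1), every diffeomorphism preserves the orientation.

\subsection{The third Postnikov stage}\label{sub:post}
Let $K=K(H_2(M),2)$ and $\pi=\pi_3(M)$, and let $M\to P$ be the third Postnikov stage. Thus $M\to P$ is $4$-connected, and $P\to K$ is a principal fibration with fibre $K(\pi,3)$.

\begin{lemma}\label{H4}
The map $H_4(M)\to H_4(P)$ is an isomorphism, and $\pi\cong\z_2^{23}\oplus\z_5$. The groups $H_5(P)$ and $H_9(P)$ are finite $2$-groups.
\end{lemma}
\begin{proof}
The map is onto by connectivity. The composite $H_4(M)\to H_4(K)$ is dual to the cup product. By Proposition \ref{ring} it is injective with cokernel $\z_2^{23}\oplus\z_5$. The exact sequence $H_4(P)\to H_4(K)\to\pi\to H_3(P)=0$ identifies this cokernel with $\pi$.

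For a prime $p\neq2,5$ the map $P\to K$ is a $p$-local equivalence. Through degree $10$, the ring $H^*(K(\pi,3);\z_5)$ is free graded commutative on a class $\iota$ of degree $3$ and its Bockstein. As $H^3(P;\z_5)=0$, the class $\iota$ transgresses to a non-zero element of the polynomial ring $H^*(K;\z_5)$. Hence $H^*(P;\z_5)$ vanishes in odd degrees $\leq9$.
\end{proof}

We identify the cohomology of $P$ with that of $M$ in degrees $\leq4$. The next proposition collects what we need at the prime $2$. It is proved in the Appendix.

\begin{prop}\label{mod2}
Write $H^i=H^i(P;\z_2)$. There are classes $u_1,\dots,u_{22}\in H^5$ such that the following statements hold.
\begin{enumerate}
\item Let $g,g'\colon Y\to P$ have homotopic projections to $K$. Then for each $j$ there is $c\in H^3(Y;\z_2)$ with $g'^*u_j=g^*u_j+Sq^2c+\delta c$.
\item The group $H_5(P)$ and the $2$-primary torsion of $H_8(P)$ have exponent $2$.
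\item The sequence $H^4\stackrel{Sq^2}{\longrightarrow}H^6\stackrel{Sq^2}{\longrightarrow}H^8$ is exact, and multiplication by $\delta^2$ is injective on $H^2$.
\item The map $(H^4)^{22}\to H^9$, $(h_j)\mapsto\sum h_ju_j$, is injective. Its image meets
$$Sq^1H^8+Sq^2H^7+(Sq^4+\delta^2)H^5$$
in a subspace of dimension at most $1$.
\end{enumerate}
\end{prop}

\section{The bordism class of the mapping torus}\label{sec:bord}
In this section we compare $I(M)$ with a bordism group.

\subsection{The normal 3-type}
Let $\hat p_1$ be the generator of $H^4(BSpin)$ with $2\hat p_1=p_1$. Its value on the stable normal bundle of $M$ is a class in $H^4(M)=H^4(P)$. These two classes define a homotopy pullback
$$B=P\times_{K(\z,4)}BSpin.$$
The fibre of $B\to P$ is $BString$, which is $7$-connected. The normal Gauss map lifts to a $4$-connected map $\bar\nu\colon M\to B$. By Lemma \ref{H4}, $\bar\nu$ is an isomorphism on $H_4$. We write $\Omega_*(B)$ for the bordism groups of manifolds with a normal $B$-structure.

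Let $T_f$ be the mapping torus of $f\in I(M)$. For any coefficients, the Wang sequence gives
\begin{equation}\label{wang}
H^{2i}(T_f)\cong H^{2i}(M)\cong H^{2i+1}(T_f).
\end{equation}
Therefore the spin structure of $M$ and the map $M\to K$ extend over $T_f$. The two remaining obstructions to extending $\bar\nu$ lie in $H^4(T_f,M;A)\cong H^3(M;A)=0$, for $A=\pi$ and $A=\z$. So $\bar\nu$ extends to a $B$-structure on $T_f$, though not uniquely.

Choose such structures on $T_f$ and $T_g$. Gluing $T_f\times[0,1]$ to $T_g\times[0,1]$ along neighbourhoods of a fibre gives a $B$-bordism from $T_f\sqcup T_g$ to $T_{fg}$. The negative of $T_f$ is $T_{f^{-1}}$, with a structure of the same kind. Hence the pairs $(f,[T_f])$, taken over all extensions of $\bar\nu$, form a subgroup of $I(M)\times\Omega_9(B)$. Let $J\subset\Omega_9(B)$ be the subgroup of classes which occur for $f=\mathrm{id}$. We obtain a homomorphism
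$$\Phi\colon I(M)\longrightarrow\Omega_9(B)/J,\qquad f\mapsto[T_f].$$

\subsection{The image of $\Phi$}
\begin{prop}\label{onto}
$\Phi$ is surjective.
\end{prop}
\begin{proof}
Let $Y$ be a connected closed $9$-dimensional $B$-manifold. Put $W=(M\times[0,1])\#Y$, with ends $M_0$ and $M_1$. By surgery below the middle dimension \cite{Kre}, we may assume that $W\to B$ is $4$-connected. Then $W$ is simply connected and $H_i(W,M_t)=0$ for $i\leq3$ and $t=0,1$. Since $H_4(M_t)\cong H_4(B)$ and $H_5(M)=0$, we have
$$H_4(W,M_t)\cong G:=\mathrm{Ker}(H_4(W)\to H_4(B)),\qquad H_5(W,M_t)\cong H_5(W).$$

We kill $G$ by the argument of Kervaire and Milnor \cite[\S5]{KM}. Every $\lambda\in G$ lifts to $H_5(B,W)=\pi_5(B,W)$. So $\lambda$ is represented by an embedded $S^4\times D^5$ on which we can do surgery compatibly with the $B$-structure. Let $W'$ be the result, $G'$ its kernel, and $\lambda'\in G'$ the class of the belt sphere. The map $W'\to B$ is again $4$-connected. The trace of the surgery shows that $G/\langle\lambda\rangle\cong G'/\langle\lambda'\rangle$.

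Suppose that $\lambda$ generates an infinite cyclic summand of $G$. By Poincar\'e duality some class in $H_5(W)$ has intersection number $1$ with $\lambda$. Then $\lambda'=0$ and $G'\cong G/\langle\lambda\rangle$. So we can remove the free part of $G$ without changing the torsion.

Now suppose that $G$ is finite and $\lambda\neq0$. Rational linking numbers of $4$-cycles in a $9$-manifold are skew-symmetric, and two parallel copies of the core of $S^4\times D^5$ can be interchanged by an isotopy. Their linking number is therefore zero. So in the complement of the core, the longitude has finite order, while the meridian has infinite order. Hence $\lambda'$ has infinite order, and the torsion of $G'$ embeds in $G/\langle\lambda\rangle$. By induction on $|G|$ we reach $G=0$.

By duality $W$ is now an $h$-cobordism. A product structure on it gives a diffeomorphism $f$ of $M$. Both ends map to $B$ by $\bar\nu$, so $f$ acts trivially on $H^2(M)$ and lies in $I(M)$. Identifying the two ends of $W$ gives $[T_f]=[M\times S^1]+[Y]$. Thus $\Phi(f)=[Y]$.
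\end{proof}

\subsection{The kernel of $\Phi$}
\begin{prop}\label{kernel}
If $\Phi(f)=0$, then $f^8$ is isotopic to the identity.
\end{prop}
\begin{proof}
For a suitable extension of $\bar\nu$, the mapping torus bounds a $B$-manifold $W^{10}$. We may assume that $W\to B$ is $5$-connected. Write $T_f=V_0\cup V_1$ with $V_t\cong M\times[0,1]$, and regard $W$ as a relative bordism from $V_0$ to $V_1$.

The inclusions $V_t\to W$ are isomorphisms on $H_i$ for $i\leq4$. By duality, $H_*(W,V_t)$ is free and concentrated in degree $5$, where it equals $H_5(W)$. So $H_5(W)$ carries a unimodular skew-symmetric intersection form. Let $\rho\colon H_5(W)\to H_5(B)$ be the induced map. Its target has exponent $2$ by Proposition \ref{mod2}(2). Elements of $\mathrm{Ker}\,\rho$ lift to $H_6(B,W)=\pi_6(B,W)$, so they are represented by embedded spheres. The normal bundle of such a sphere lies in $\pi_4(SO(5))=\z_2$, and is additive under connected sum of disjoint spheres.

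Call $W$ \emph{good} if some Lagrangian direct summand of $H_5(W)$ has a basis represented by embedded spheres with trivial normal bundles. In that case the Whitney trick makes these spheres disjoint, and surgery on them turns $W$ into a relative $h$-cobordism. Then $f$ is pseudo-isotopic to the identity, hence isotopic to it by Cerf's theorem \cite{Cerf}.

Stacking $k$ copies of $W$ along $V_0$ and $V_1$ gives a coboundary $W_k$ of $T_{f^k}$ with the same properties as $W$. Its intersection form is the orthogonal sum of $k$ copies of $H_5(W)$. It suffices to show that $W_2$ or $W_8$ is good.

Let $x_i,y_i$ be a symplectic basis of $H_5(W)$. The elements $(x_i,x_i)$ and $(y_i,-y_i)$ span a Lagrangian summand of $H_5(W_2)$. They lie in $\mathrm{Ker}\,\rho$, because $2H_5(B)=0$. Represent them by disjoint spheres. After taking connected sums, we get a basis $e_1,\dots,e_m$ of this summand in which $e_2,\dots,e_m$ have trivial normal bundles. If $e_1$ has one too, then $W_2$ is good.

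Otherwise extend to a symplectic basis $e_i,d_i$ of $H_5(W_2)$. Use superscripts $s=1,\dots,4$ for the four copies of $W_2$ in $W_8$. The classes
$$e_i^{(s)}\ \ (i\geq2),\qquad e_1^{(s)}+e_1^{(s+1)}\ \ (s\leq3),\qquad (d_1^{(1)}-d_1^{(2)})+(d_1^{(3)}-d_1^{(4)})$$
form a basis of a Lagrangian summand of $H_5(W_8)$. The class $d_1^{(1)}-d_1^{(2)}$ lies in $\mathrm{Ker}\,\rho$, so it is represented by an embedded sphere in $W_4$. Thus each class of the second or third kind is the connected sum of two disjoint spheres with isomorphic normal bundles. So $W_8$ is good.
\end{proof}

\section{Computation of the Torelli group}\label{sec:comp}
It remains to study $\Omega_9(B)/J$. Filtering $B$ by the skeleta of $P$ gives the twisted Atiyah--Hirzebruch spectral sequence (see \cite{Tei})
$$E^2_{p,q}=H_p(P;\Omega_q^{String})\Longrightarrow\Omega_{p+q}(B).$$
The coefficient groups are as follows \cite{Gia}.
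\begin{center}
\begin{tabular}{|l|c|c|c|c|c|c|c|c|c|c|}
\hline
$q$&$0$&$1$&$2$&$3$&$4$&$5$&$6$&$7$&$8$&$9$\\
\hline
$\Omega_q^{String}$&$\z$&$\z_2$&$\z_2$&$\z_{24}$&$0$&$0$&$\z_2$&$0$&$\z\oplus\z_2$&$\z_2^2$\\
\hline
\end{tabular}
\end{center}
For $1\leq q\leq6$ these are the stable stems, generated by $\eta$, $\eta^2$, $\nu$ and $\nu^2$, with $\eta^3=12\nu$. The class $\eta$ is detected by $Sq^2$. The class $\nu$ is detected by $Sq^4$ at the prime $2$ and by $\mathcal P^1$ at the prime $3$. The corresponding differentials are dual to these operations on the Thom spectrum. By \eqref{char}, the Thom class $U$ satisfies
$$Sq^1U=Sq^2U=0,\qquad Sq^4U=\delta^2U,\qquad\mathcal P^1U=0.$$
Lemma \ref{H4} and the table show that $\Omega_9(B)$ is finite, with only $2$-torsion and $3$-torsion.

\subsection{A Kreck--Stolz type invariant}
Let $Y$ be a closed oriented $9$-manifold with a map to $K$. Suppose we are given a trivialization of $p_1(Y)$ modulo $3$, that is, a null-homotopy of the corresponding map $Y\to K(\z_3,4)$.

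Since $K$ has only even cells, $\Omega_9^{SO}(K)$ is a $2$-group. Choose an oriented $W\to K$ with $\partial W=kY$, where $k$ is a power of $2$. The trivialization lifts $p_1(W)$ to a class $\bar p\in H^4(W,\partial W;\z_3)$. For $x\in H^2(K)=H^2(M)$ put
$$e(Y)(x)=k^{-1}\langle\bar p\,x^3,[W,\partial W]\rangle\in\z_3.$$
This is additive in $x$. On a closed oriented $10$-manifold, the Wu formula gives $p_1x^3=\pm\mathcal P^1(x^3)=0$ modulo $3$. So $e(Y)$ is independent of $W$ and $k$.

The class $p_1$ vanishes in $H^4(B;\z_3)$. Fixing a trivialization on $B$, we get a homomorphism
$$e\colon\Omega_9(B)\longrightarrow\Hom(H^2(M),\z_3).$$

\begin{prop}\label{three}
The homomorphism $e$ restricts to an isomorphism on the $3$-primary part of $\Omega_9(B)$.
\end{prop}
\begin{proof}
Localize at $3$. Then $P\simeq K$, and we may filter by the skeleta of $K$. The only term of total degree $9$ is $E^2_{6,3}=H_6(K;\z_3)$. It supports no differential, because the only possible target $E_{0,8}$ is torsion free. The only incoming differential is $d^4\colon H_{10}(K)\to H_6(K;\z_3)$. So $\Omega_9(B)_{(3)}$ is dual to the kernel of $\mathcal P^1$ on $H^6(K;\z_3)$.

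Write $H^*(K;\z_3)=\z_3[x_1,\dots,x_{23}]$, so that $\mathcal P^1=\sum x_i^3\,\partial/\partial x_i$. The regular sequence $x_1^3,\dots,x_{23}^3$ has no non-zero relation with quadratic coefficients. So a cubic is killed by $\mathcal P^1$ exactly when all its partial derivatives vanish. The kernel is therefore the space of cubes $x^3$.

We now identify this duality with $e$. Represent a bordism class by a manifold $Y$ mapping to the $6$-skeleton $K^{(6)}$. As $K^{(6)}$ has only even cells, we may take $W$ to map to $K^{(6)}$ as well. For each $6$-cell $\sigma$, let $Y_\sigma$ and $W_\sigma$ be the transverse preimages of its centre. Then $[Y]$ is represented in $E^2_{6,3}$ by $\sum_\sigma[Y_\sigma]\,\sigma$.

The normal bundle of $W_\sigma$ in $W$ is trivial. So $k^{-1}\langle\bar p,[W_\sigma,\partial W_\sigma]\rangle$ is the relative Pontrjagin number of $Y_\sigma$ modulo $3$. This number defines an isomorphism $(\Omega_3^{String})_{(3)}\cong\z_3$. Under it,
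$$e(Y)(x)=\Big\langle x^3,\sum_\sigma[Y_\sigma]\,\sigma\Big\rangle,$$
as required.
\end{proof}

\begin{lemma}\label{S}
For $f\in I(M)$, the element $S(f):=e(T_f)$ does not depend on the trivialization of $p_1(T_f)$ modulo $3$. In particular $e(J)=0$.
\end{lemma}
\begin{proof}
Two trivializations differ by a class $c\in H^3(T_f;\z_3)$. The corresponding values of $e(T_f)(x)$ differ by $\pm\langle cx^3,[T_f]\rangle$. Let $y\in H^2(M;\z_3)$ correspond to $c$ under \eqref{wang}. Then the difference is $\pm\langle yx^3,[M]\rangle$, which vanishes modulo $3$ by Proposition \ref{ring}(1). For $f=\mathrm{id}$ we may therefore use a trivialization which extends over $M\times D^2$. This gives $e(M\times S^1)=0$.
\end{proof}

\subsection{A Johnson homomorphism}
The classes $u_j$ of Proposition \ref{mod2} give characteristic numbers $\langle hu_j,[Y]\rangle$ of a $9$-dimensional $B$-manifold $Y$, for $h\in H^4(M;\z_2)$. Together they form a homomorphism
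$$t\colon\Omega_9(B)\longrightarrow\Hom(H^4(M;\z_2),\z_2)^{22}=H_4(M;\z_2)^{22}.$$

\begin{lemma}\label{tJ}
Every map $g\colon M\times S^1\to P$ satisfies $g^*u_j=0$. In particular $t(J)=0$.
\end{lemma}
\begin{proof}
Let $g'$ be the projection $M\times S^1\to M$ followed by $g|_M$. Then $g$ and $g'$ agree on $H^2$, and $g'^*u_j=0$ because $H^5(M;\z_2)=0$. By Proposition \ref{mod2}(1), $g^*u_j=Sq^2c+\delta c$ for some $c\in H^3(M\times S^1;\z_2)$. Write $c=x\theta$, where $x\in H^2(M;\z_2)$ and $\theta$ generates $H^1(S^1;\z_2)$. Then $g^*u_j=(x^2+\delta x)\theta=0$ by \eqref{square}.
\end{proof}

\begin{prop}\label{two}
The image of $t$ has index at most $4$.
\end{prop}
\begin{proof}
Let $Z\subset H_9(P)$ consist of the classes whose reductions modulo $2$ annihilate $Sq^2H^7+(Sq^4+\delta^2)H^5$. By Proposition \ref{mod2}(2), every class in $H_9(P;\z_2)$ which annihilates $Sq^1H^8$ is the reduction of an integral class. So by Proposition \ref{mod2}(4), evaluation on the classes $hu_j$ maps $Z$ onto a subgroup of index at most $2$ in $H_4(M;\z_2)^{22}$. It remains to show that a subgroup of index at most $2$ in $Z\subset E^2_{9,0}$ consists of permanent cycles. By the table, five differentials have to be considered.
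\begin{enumerate}
\item The differential $d^2\colon E^2_{9,0}\to E^2_{7,1}$ is dual to $Sq^2$, so it vanishes on $Z$.
\item The target of $d^3$ is the homology of $E^2_{8,1}\to E^2_{6,2}\to E^2_{4,3}$. The first map is dual to $Sq^2$. The second is dual to $Sq^2$, followed by the injection $H_4(P;\z_2)\to H_4(P;\z_{24})$. So $E^3_{6,2}=0$ by Proposition \ref{mod2}(3).
\item The target of $d^4$ is a quotient of $H_5(P;\z_{24})$. Reduction modulo $2$ identifies this group with $H_5(P;\z_2)$, since $H_4(P)$ is free and $2H_5(P)=0$. The differential is induced by the dual of $Sq^4+\delta^2$, so it vanishes on $Z$.
\item The target of $d^7$ is $E^7_{2,6}$. The term $E_{6,3}$ supports no $d^2$ or $d^3$. The differential $d^4\colon E^4_{6,3}\to E^4_{2,6}$ is induced by the dual of $Sq^4+\delta^2=\delta^2\colon H^2\to H^6$. It is onto by Proposition \ref{mod2}(3), so $E^7_{2,6}=0$.
\item The target of $d^9$ is a quotient of $\z\oplus\z_2$ by a finite subgroup. As $Z$ is finite, its image has order at most $2$.
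\end{enumerate}
This proves the proposition.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{S}, $S=e\circ\Phi$ is a homomorphism. It is onto by Propositions \ref{onto} and \ref{three}. Let $I_2(M)$ be its kernel. The group $\Phi(I_2(M))$ is a $2$-group by Proposition \ref{three}. So by Proposition \ref{kernel} every element of $I_2(M)$ has $2$-power order. As $I(M)$ is finite \cite{KS21}, this proves (1).

The map $h\times\mathrm{id}$ induces an orientation preserving diffeomorphism from $T_{h^{-1}fh}$ to $T_f$. It pulls back $x$ to $h^*x$. Thus (2) follows from Lemma \ref{S}.

By Lemma \ref{tJ} we may put $\tau=t\circ\Phi$. Then (3) follows from Propositions \ref{onto} and \ref{two}, since $22\cdot276=6072$. If $f$ is homotopic to the identity, then $T_f$ is homotopy equivalent to $M\times S^1$. So $\tau(f)=0$ by Lemma \ref{tJ}, which proves (4).
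\end{proof}

The subgroup $I_2(M)$ has odd index, so it has the same image under $\tau$ as $I(M)$. It therefore needs at least $6070$ generators.

\begin{proof}[Proof of Corollary \ref{teich}]
We use three known results. Let $C$ be a connected component of $\Teich(M)$.
\begin{enumerate}
\item Complex structures with trivial Picard group occur in $C$. Each of them is the only point of $C$ with its period \cite{Ver,Loo}.
\item An automorphism of a hyperk\"ahler manifold of $K3^{[2]}$ type which acts trivially on $H^2$ is the identity \cite{Bea,HT}.
\item The stabilizer of $C$ in $\m(M)$ acts on $H^2(M)$ through the monodromy group, which has index $2$ in the isometry group of $H^2(M)$ \cite{Mar}.
\end{enumerate}
Suppose that $f\in I(M)$ preserves $C$. By (1) it fixes a point of $C$, so it is isotopic to a holomorphic automorphism. By (2) it is trivial. Hence $I(M)$ acts freely on the set of components.

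All complex structures in $\Teich(M)$ are deformation equivalent, so $\m(M)$ acts transitively on the components. By Proposition \ref{ring}(1), a diffeomorphism preserves the form on $H^2(M)$ up to sign. The sign is positive, as the signature is $(3,20)$. By (3), $I(M)$ therefore has one or two orbits. The number of components is $|I(M)|$ or $2|I(M)|$, and Theorem \ref{main} applies.
\end{proof}

\section{Appendix}
Here we prove Proposition \ref{mod2}. Coefficients are now $\z_2$. Put
$$A=H^2(P),\qquad R=\z_2[\delta,a_1,\dots,a_{22}]/(r_1,\dots,r_{22}),\qquad\bar R=R/(r_0).$$
Let $N\subset R$ be the annihilator of $r_0$. Subscripts on $R$, $\bar R$ and $N$ denote polynomial degree.

\begin{lemma}\label{alg}
We have $N_0=N_1=0$ and $N_2=\langle q\rangle$. Multiplication by $\delta$ is injective on $\bar R_k$ for $k\leq3$.
\end{lemma}
\begin{proof}
The ring $R$ is free over $\z_2[\delta]$ on the square-free monomials in the $a_j$. Setting $\delta=1$ identifies $R_k$ with the functions $\z_2^{22}\to\z_2$ of degree at most $k$. Multiplication by $\delta$ becomes the inclusion, and $r_0$ becomes $1+q$.

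The associated graded ring of this degree filtration is an exterior algebra. The leading term $\omega$ of $q$ is non-degenerate, so $\omega=\sum_{i=1}^{11}e_if_i$ in a suitable basis. Multiplication by $\omega$ is injective in degrees $0$ and $1$. In degree $2$ its kernel is $\langle\omega\rangle$. Indeed, let $\omega\beta=0$. A monomial of $\beta$ not of the form $e_if_i$, multiplied by a disjoint $e_lf_l$, could not cancel. So $\beta=\sum c_ie_if_i$, and then $c_i+c_l=0$ for all $i\neq l$.

Let $g$ be a function of degree at most $2$. We have $(1+q)q=0$. After adding $q$ to $g$ if necessary, we see that either $g=0$ or $\deg((1+q)g)=\deg g+2$. This gives the statement on $N$. It also shows that for $k\leq3$, an element of $(1+q)R_{k-1}$ of degree at most $k$ lies in $(1+q)R_{k-2}$. That is the statement on $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mod2}]
Consider the Serre spectral sequence of $P\to K$. The cohomology of the fibre is polynomial on the classes $Sq^I\iota_k$, where $0\leq k\leq22$ and $I$ is admissible of excess less than $3$. We choose the $\iota_k$ so that they transgress to the $r_k$. From
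$$Sq^2r_j=\delta r_j,\qquad Sq^2(a_ia_j)=a_jr_i+a_ir_j\qquad(i,j\geq1)$$
we get relations
\begin{equation}\label{rel}
Sq^2r_k=\sum_lc_{kl}r_l,\qquad c_{kl}\in A.
\end{equation}
Here $c_{00}=0$, and for $j\geq1$ we have $c_{jj}=\delta$ and $c_{jl}=0$ if $l\neq j$. In particular the ideal $(r_0,\dots,r_{22})$ is closed under Steenrod operations.

The first non-zero differential is the Koszul differential of $r_0,\dots,r_{22}$. As $r_1,\dots,r_{22}$ is a regular sequence, the next page is
$$(\bar R\oplus N\iota_0)\otimes\z_2[\iota_k^2,\ Sq^I\iota_k\ (I\neq\emptyset)].$$
The first factor lies in rows $0$ and $3$. The generators of the second are transgressive, with transgressions in the above ideal. So there are no further differentials.

The relations \eqref{rel} define secondary classes $u_k\in H^5$ which restrict to $Sq^2\iota_k$ on the fibre. Under the action $m\colon K(\pi,3)\times P\to P$ they satisfy the usual formula (see \cite{Tho})
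\begin{equation}\label{act}
m^*u_k=1\otimes u_k+Sq^2\iota_k\otimes1+\sum_l\iota_l\otimes c_{kl}.
\end{equation}
Two lifts to $P$ of one map $Y\to K$ differ by this action. This proves (1).

Every class in $H^4$ is the reduction of an integral class, by Lemma \ref{H4}. Choose $\gamma_k\in H^4$ restricting to $Sq^1\iota_k$, and put
$$v_k=Sq^1u_k,\qquad s_k=Sq^2\gamma_k,\qquad y_k=Sq^3\gamma_k.$$
These restrict to $\iota_k^2$, $Sq^2Sq^1\iota_k$ and $Sq^3Sq^1\iota_k$. Let $z\in H^7$ represent $q\iota_0$. By Lemma \ref{alg}, the graded pieces of the Serre filtration are the direct sums shown below.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
filtration&$0$&$2$&$4$&$6$&$8$\\
\hline
$H^4$&$\gamma_k$&&$\bar R_2$&&\\
$H^5$&$u_k$&&&&\\
$H^6$&$v_k,\ s_k$&$A\gamma_k$&&$\bar R_3$&\\
$H^7$&$y_k$&$Au_k$&$z$&&\\
$H^8$&$\gamma_k\gamma_l\ (k\leq l)$&$Av_k,\ As_k$&$\bar R_2\gamma_k$&&$\bar R_4$\\
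$H^9$&$\gamma_lu_k,\ Sq^4u_k$&$Ay_k$&$\bar R_2u_k$&$N_3\iota_0$&\\
\hline
\end{tabular}
\end{center}

The operation $Sq^1$ is injective on $H^5$, and it maps $\bigoplus As_k$ isomorphically to $\bigoplus Ay_k$. All other entries in the row of $H^8$ are reductions of integral classes. So in degrees $5$ and $8$ every class killed by $Sq^1$ is such a reduction. This proves (2). It also shows that $Sq^1H^8=\bigoplus Ay_k$.

By \eqref{square}, $Sq^2$ acts on $\bar R_i$ as multiplication by $i\delta$. So $Sq^2H^4$ is spanned by the $s_k$, and $Sq^2s_k=Sq^3Sq^1\gamma_k=0$. For $x\in A$, the leading terms of $Sq^2v_k$ and $Sq^2(x\gamma_k)$ are $\gamma_k^2$ and $xs_k$. Finally, $Sq^2$ is injective on $\bar R_3$, and $\delta^2$ is injective on $\bar R_1$, by Lemma \ref{alg}. This proves (3).

The table shows that the sum $L=\bigoplus_{j\geq1}H^4u_j$ is direct, which is the first claim in (4). For the second we need the formula
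\begin{equation}\label{sq2u}
Sq^2u_k\equiv y_k+\sum_lc_{kl}u_l\pmod z.
\end{equation}
The term $y_k$ comes from $Sq^2Sq^2=Sq^3Sq^1$ on the fibre. To find the coefficients of the $u_l$, apply $m^*$ and compare the terms $Sq^2\iota_l\otimes x$ with $x\in A$, using \eqref{act}. No such term occurs in $m^*y_k=1\otimes y_k+Sq^3Sq^1\iota_k\otimes1$. None occurs in $m^*z$ either, since $z$ has filtration $4$. This gives \eqref{sq2u}.

Let $D\subset H^9$ be the sum of $\bigoplus Ay_k$ and the classes of filtration $6$. Then $D\cap L=0$ and $Az\subset D$. We have $Sq^2y_k=(Sq^5+Sq^4Sq^1)\gamma_k=0$. For $x\in A$ and $j\geq1$, formulas \eqref{square} and \eqref{sq2u} give
$$Sq^2(xu_j)\in D,\qquad Sq^2(xu_0)\equiv\delta xu_0\pmod{D+L}.$$
Let $x$ run through a basis of $A$. By the table and Lemma \ref{alg}, the classes $Sq^2(xu_0)$ and $(Sq^4+\delta^2)u_k$ are linearly independent modulo $D+L$. Together with $D$ they therefore span a subspace $D'$ with $D'\cap L=0$. Since
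$$Sq^1H^8+Sq^2H^7+(Sq^4+\delta^2)H^5\subset D'+\langle Sq^2z\rangle,$$
this proves (4).
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bea} A. Beauville, \emph{Some remarks on K\"ahler manifolds with $c_1=0$}, in: Classification of algebraic and analytic manifolds (Katata, 1982), Progr. Math. 39, Birkh\"auser, 1983.
\bibitem{BNS} S. Boissi\`ere, M. Nieper-Wi\ss kirchen and A. Sarti, \emph{Smith theory and irreducible holomorphic symplectic manifolds}, J. Topol. 6 (2013).
\bibitem{Cerf} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970).
\bibitem{Gia} V. Giambalvo, \emph{On $\langle8\rangle$-cobordism}, Illinois J. Math. 15 (1971).
\bibitem{HT} B. Hassett and Y. Tschinkel, \emph{Hodge theory and Lagrangian planes on generalized Kummer fourfolds}, Mosc. Math. J. 13 (2013).
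\bibitem{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963).
\bibitem{Kre} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).
\bibitem{KS21} M. Kreck and Y. Su, \emph{Finiteness and infiniteness results for Torelli groups of (hyper-)K\"ahler manifolds}, Math. Ann. 381 (2021).
\bibitem{KS19} M. Kreck and Y. Su, \emph{Mapping class group of manifolds which look like the product of two spheres}, arXiv:1907.05693.
\bibitem{Loo} E. Looijenga, \emph{Teichm\"uller spaces and Torelli theorems for hyperk\"ahler manifolds}, Math. Z. 298 (2021).
\bibitem{Mar} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in: Complex and differential geometry, Springer Proc. Math. 8, 2011.
\bibitem{OG} K. O'Grady, \emph{Irreducible symplectic 4-folds numerically equivalent to $(K3)^{[2]}$}, Commun. Contemp. Math. 10 (2008).
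\bibitem{Shen} M. Shen, \emph{Hyperk\"ahler manifolds of Jacobian type}, J. Reine Angew. Math. 712 (2016).
\bibitem{Tei} P. Teichner, \emph{On the signature of four-manifolds with universal covering spin}, Math. Ann. 295 (1993).
\bibitem{Tho} E. Thomas, \emph{Postnikov invariants and higher order cohomology operations}, Ann. of Math. 85 (1967).
\bibitem{Ver} M. Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. 162 (2013); erratum, Duke Math. J. 169 (2020).
\end{thebibliography}

\end{document}
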